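\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\DeclareMathOperator{\CFK}{CFK}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\tr}{tr}

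\title{Mutation, correction terms and knot Floer complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that genus 2 mutation preserves the Heegaard Floer correction terms of rational homology spheres. We deduce that the full bigraded knot Floer complexes of Conway mutants, and more generally of genus 2 mutants, agree up to acyclic summands. In particular, $\tau$, $\varepsilon$, $\nu^+$ and $\Upsilon$ are mutation invariants. The acyclic summands cannot be omitted, and the theorem on correction terms fails in every genus greater than~2.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a knot in $S^3$ which meets an embedded sphere transversely in four points. The sphere splits $K$ into two 4-ended tangles. If we reglue them after a half-rotation which swaps the ends in pairs, we obtain a \textbf{Conway mutant} $K'$ of $K$.

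In \cite{Z1}, Zibrowius proves symmetry relations for polynomial and homological invariants of such tangles. The polynomial relations imply that the multivariable Alexander polynomial is mutation invariant once the colours of the two open strands are identified. He later strengthened the homological relations and showed that the relatively $\delta$-graded group $\widehat{\mathrm{HFL}}$ is mutation invariant \cite{Z2}, following a conjecture of Baldwin and Levine \cite{BL}. That theorem forgets the Alexander grading, as well as all differentials that cross basepoints. Some loss is unavoidable, since the Conway and Kinoshita--Terasaka knots have different bigraded knot Floer homology \cite{OSmut}. In this paper, we keep both gradings and all differentials, and we show that mutation can only change an acyclic direct summand.

All manifolds are smooth and oriented. Floer homology and equivariant cohomology have coefficients in $\F=\Z/2$.

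\subsection*{Correction terms of mutants}
We work with the following more general operation.

\begin{definition}\label{def:mutation}
Let $F$ be a closed connected surface of genus $h$ which splits a 3-manifold as $Y=Y_1\cup_F Y_2$. Let $\iota$ be a hyperelliptic involution of $F$, ie an orientation-preserving involution with $2h+2$ fixed points. We say that $Y'=Y_1\cup_\iota Y_2$ is obtained from $Y$ by \textbf{genus $h$ mutation}. A link $L$ in $Y\smallsetminus F$ gives rise to a \textbf{mutant link} $L'$ in $Y'$.
\end{definition}

Every Conway mutation of a knot is a composite of at most two genus 2 mutations, see lemma~\ref{lem:conway}. Moreover, every genus 2 mutant of $S^3$ is again $S^3$ \cite{Rub87,DGST}. Our main result concerns the correction terms $d(Y,\s)$ of Ozsv\'ath and Szab\'o \cite{OSd}.

\begin{theorem}[\ref{thm:d} and \ref{prop:sharp}]\label{thm:introd}
Let $Y'$ be obtained from a rational homology sphere $Y$ by a mutation of genus $h\leq2$. Then there is a bijection $\s\mapsto\s'$ from $\Spinc(Y)$ to $\Spinc(Y')$ such that
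\[ d(Y,\s)=d(Y',\s'). \]
For every $h\geq3$, there are genus $h$ mutant $\Z$-homology spheres with different correction terms.
\end{theorem}

\subsection*{Bigraded mutation invariance}
For a knot $K$ in a $\Z$-homology sphere, let $\CFK(K)$ denote the full knot Floer complex \cite{OSK}, viewed as a bigraded complex over $\F[U,V]$. It carries the same information as the doubly filtered complex $\CFK^\infty(K)$. We call a complex \textbf{acyclic} if its homology vanishes after inverting $UV$.

\begin{theorem}[\ref{thm:knots}]\label{thm:introknots}
Let $K$ be a knot in a $\Z$-homology sphere and $K'$ a Conway mutant or a genus 2 mutant of $K$. Then there are a complex $C_0$, acyclic complexes $A$ and $A'$, and homotopy equivalences
\[ \CFK(K)\simeq C_0\oplus A\quad\text{and}\quad \CFK(K')\simeq C_0\oplus A' \]
which preserve the absolute bigrading.
\end{theorem}

The example from \cite{OSmut} shows that $A$ and $A'$ can differ. However, the usual concordance invariants extracted from $\CFK$ do not see acyclic summands \cite{Hom,DHST}.

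\begin{corollary}\label{cor:intro}
For knots in $S^3$, the invariants $\tau$, $\nu$, $\nu^+$, $\varepsilon$, $V_k$, $\Upsilon$ and $\varphi_j$ are preserved by Conway mutation and by genus 2 mutation.
\end{corollary}

Baldwin and Sivek \cite{BS} list the invariance of $\tau$ under Conway mutation as an open problem, and suggest that it should even hold for genus 2 mutation. Corollary~\ref{cor:intro} settles both cases. For links, we show that genus 2 mutation preserves the multivariable $H$-function, see theorem~\ref{thm:links}.

Theorem~\ref{thm:introknots} complements the result of \cite{Z2}, but does not imply it, since we have no control over $A$ and $A'$. For the same reason, we do not settle Moore and Starkston's conjecture that genus 2 mutation preserves the total rank of $\widehat{\mathrm{HFK}}$ \cite{MS}.

\subsection*{Comparing two copies with two copies}
The proofs use a 4-manifold $X$ whose boundary consists of \emph{two} copies of $Y$ and \emph{two} copies of $-Y'$, together with an involution which swaps the copies. For a Conway sphere, this construction already has an elementary consequence. We write $K^r$ for the reverse of $K$, $-K$ for its concordance inverse and $g_4$ for the 4-ball genus.

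\begin{theorem}[\ref{thm:genusone} and \ref{cor:slicetorus}]
Let $K,K'\subset S^3$ be Conway mutants and let $\phi$ be an integer-valued concordance homomorphism with $|\phi|\leq g_4$ and $\phi(J^r)=\phi(J)$ for all knots $J$. Then $\phi(K)=\phi(K')$.
\end{theorem}

In genus $h$, the manifold $X$ has $b^+=h$, so the usual inequality for correction terms does not apply. Instead, we combine the involution with charge conjugation to obtain a $\Pin(2)$-symmetry of the Seiberg--Witten equations on $X$. The Euler class of $H^+(X)$ is then $q^h\in H^*(B\Pin(2))=\F[q,v]/(q^3)$, which is non-zero precisely for $h\leq2$. Because the two copies are swapped, the resulting inequality involves only the ordinary correction terms.

\subsection*{Related work}
The quotient of $X$ by its involution is an orbifold cobordism from $Y$ to $Y'$. Ruberman used a cobordism of this kind to study instanton homology under genus 2 mutation \cite{Rub99}. The role of $q^2\neq0$ is familiar from $\Pin(2)$-equivariant proofs of Donaldson's theorems on spin 4-manifolds with $b^+\leq2$; see Lin \cite{Lin} for manifolds with boundary. Antilinear lifts of involutions are the basis of real Seiberg--Witten theory \cite{KMT,BH}. Those lifts square to $+1$, whereas ours squares to $-1$. Montague \cite{Mon} develops relative Bauer--Furuta invariants for cyclic actions on spin 4-manifolds. Finally, mutation invariance of Rasmussen's invariant is due to Kotelskiy, Watson and Zibrowius \cite{KWZ}; corollary~\ref{cor:slicetorus} gives a new proof.

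\section{The mutation cobordism}\label{sec:cobordism}

We use the notation of definition~\ref{def:mutation} and assume that $Y$ is closed. The involution $\iota$ acts on $H_1(F)$ by $-1$. By the Mayer--Vietoris sequence, the map $(x_1,x_2)\mapsto(-x_1,x_2)$ on $H_1(Y_1)\oplus H_1(Y_2)$ therefore descends to an isomorphism
\[ \eta\colon H_1(Y)\longrightarrow H_1(Y'). \]
In particular, if $Y$ is a rational or integral homology sphere, so is $Y'$.

\begin{definition}\label{def:X}
Let $P=F\times D^2$, with the involution $g(x,z)=(\iota x,-z)$. Choose disjoint closed arcs $A_1,A_2,-A_1,-A_2$ which appear on $\partial D^2$ in this cyclic order. For $i=1,2$, attach $X_i=Y_i\times A_i$ to $P$ along $F\times A_i$ by the identity. Then attach a second copy of $X_i$, denoted by $gX_i$, along $F\times(-A_i)$ by the map $g$. After smoothing corners, we obtain a compact connected 4-manifold $X$. We extend $g$ to an orientation-preserving involution of $X$ by swapping $X_i$ and $gX_i$.
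\end{definition}

There is one boundary component for each gap between consecutive arcs. We orient $X$ so that the component between $A_1$ and $A_2$ is $Y$. The next component consists of $-Y_2$ and $-Y_1$ glued by $\iota$, so it is $-Y'$. Hence
\[ \partial X=M\sqcup gM,\qquad\text{where } M=Y\sqcup-Y'. \]
The fixed set of $g$ consists of $2h+2$ points in $F\times\{0\}$.

\begin{lemma}\label{lem:homology}
Suppose $Y$ is a rational homology sphere. Then $b_1(X)=0$, $b^+(X)=b^-(X)=h$, and $g$ acts trivially on $H^2(X;\R)$.
\end{lemma}

\begin{proof}
We use rational coefficients. The map $H_1(F)\to H_1(Y_1)\oplus H_1(Y_2)$ is an isomorphism. So its two components are onto and have complementary kernels, both preserved by $\iota$. The group $H_1(X)$ is the quotient of $H_1(F)$ by the sum of these kernels, and thus vanishes.

It follows that $H_3(X)$ is generated by the four boundary components, modulo their sum. So $b_3(X)=3$, and $g$ has trace $-1$ on $H_3(X)$. Since $\chi(Y_i)=\chi(F)/2$, we have $\chi(X)=-\chi(F)=2h-2$, and hence $b_2(X)=2h$. The Lefschetz fixed point formula reads
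\[ 2h+2=1+\tr(g|H_2(X))+1. \]
So the involution $g$ has trace $b_2(X)$ on $H_2(X)$, ie it acts trivially.

Now cap off $M$ and $gM$ by two copies of some 4-manifold, and let $g$ swap them. The caps do not contribute to the $g$-signature of the resulting closed manifold, which is therefore equal to $\sigma(X)$. By the $G$-signature theorem, an involution with only isolated fixed points has vanishing $g$-signature. So $\sigma(X)=0$. The intersection form of $X$ is non-degenerate, and the lemma follows.
\end{proof}

From now on, we fix a $g$-invariant metric on $X$ which is cylindrical near $\partial X$.

\begin{definition}
A \textbf{quaternionic lift} of $g$ to a $\Spinc$-structure is an antilinear isometry $\J$ of the spinor bundle $S^+\oplus S^-$ which covers $g$, intertwines Clifford multiplication and satisfies $\J^2=-1$.
\end{definition}

\begin{lemma}\label{lem:spinc}
There is a bijection $\Spinc(Y)\to\Spinc(Y')$, $\s\mapsto\s'$, with the following properties:
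\begin{enumerate}[(i)]
\item It commutes with conjugation, and $(\s+x)'=\s'+\eta(x)$ for $x\in H_1(Y)$.
\item For each $\s$, there is a $\Spinc$-structure on $X$ which admits a quaternionic lift of $g$ and restricts to $\s$ on $Y$ and to $\s'$ on $-Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Spin structures on $F$ correspond naturally to quadratic forms on $H_1(F;\F)$ \cite{J80}, so $\iota$ preserves all of them. Pull one back to $P$ and lift $g$ to an automorphism $\tilde g$ of it. Over a fixed point, $\tilde g$ is a lift of $-\mathrm{id}\in SO(4)$, ie it equals $\pm(1,-1)\in SU(2)\times SU(2)$. As $P$ is connected, $\tilde g^2=1$. Let $j_0$ be the quaternionic structure of the spinor bundle. It commutes with $\tilde g$, so $\J=j_0\tilde g$ is a quaternionic lift over $P$.

Let $\mathcal S_i$ be the set of isomorphism classes, relative to $F\times A_i$, of extensions of this $\Spinc$-structure over $X_i$. It is non-empty, because $Y_i$ is spin and $\Spinc$-structures on $F\times A_i$ are determined by $c_1$. It is therefore a torsor over $H^2(Y_i,F)\cong H_1(Y_i)$.

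Given $(\s_1,\s_2)\in\mathcal S_1\times\mathcal S_2$, we equip $X_i$ with $\s_i$ and $gX_i$ with the conjugate of $\s_i$, glued to $P$ by means of $\J$. We extend $\J$ over $X_i$ by the tautological antilinear map to the conjugate bundle, and over $gX_i$ by minus the inverse of this map. This gives a $\Spinc$-structure on $X$ with a quaternionic lift.

Restriction to the boundary defines maps from $\mathcal S_1\times\mathcal S_2$ to $\Spinc(Y)$ and to $\Spinc(Y')$. The first is affine over the surjection
\[ H_1(Y_1)\oplus H_1(Y_2)\to H_1(Y),\qquad (x_1,x_2)\mapsto x_1+x_2. \]
The second is affine over $(x_1,x_2)\mapsto -x_1+x_2\in H_1(Y')$, because $Y'$ meets $gX_1$, where we have conjugated. These two surjections differ by the isomorphism $\eta$. So the two restriction maps are onto and have the same fibres, and hence induce a bijection which is affine over $\eta$. Finally, $j_0$ identifies the structure on $P$ with its conjugate and commutes with $\J$. Thus conjugation acts on each $\mathcal S_i$ and commutes with both restriction maps.
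\end{proof}

\section{4-ended tangles and a surface of genus one}\label{sec:conway}

Let $F$ be a sphere which splits an oriented knot $K$ into tangles $T_1\subset Y_1$ and $T_2\subset Y_2$, each consisting of two arcs. The three half-rotations of $F$, together with the identity, act on $K\cap F$ as the Klein four-group. So they preserve every partition of $K\cap F$ into two pairs. In particular, a half-rotation $\iota$ either preserves the signs of all four intersection points or reverses all of them. In the first case, the mutation is called \textbf{positive}. We orient $K'$ so that it agrees with $K$ along $T_2$.

\begin{theorem}\label{thm:genusone}
Let $K,K'\subset S^3$ be Conway mutants and $J=K\#-K'$. Then $g_4(J\#J)\leq1$ if the mutation is positive, and $g_4(J\#J^r)\leq1$ otherwise.
\end{theorem}

\begin{proof}
Apply definition~\ref{def:X} to the sphere $F$. Since $Y_1$ and $Y_2$ are balls, $X$ is the complement of four balls in $S^4=(S^2\times D^2)\cup(B^3\times S^1)$. Let $\Sigma\subset X$ be the union of the four discs $(K\cap F)\times D^2$, the four bands $T_i\times A_i$ for $i=1,2$, and the images of these bands under $g$.

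The orientation of $K$ orients the discs and the first four bands compatibly. The involution $g$ preserves the orientations of all discs if the mutation is positive, and reverses all of them otherwise. So the orientation extends over the other four bands. The boundary of $\Sigma$ consists of $K$ and $-K'$, together with a second copy of each, which is reversed unless the mutation is positive.

The surface $\Sigma$ is connected, has four boundary components and satisfies $\chi(\Sigma)=4-8$. So it has genus one. Now join its boundary components by three disjoint arcs in $\Sigma$ and remove neighbourhoods of these arcs from $X$. What remains is a 4-ball containing a surface of genus one, whose boundary is the connected sum of the four knots.
\end{proof}

\begin{corollary}\label{cor:slicetorus}
Let $\phi$ be an integer-valued concordance homomorphism with $|\phi|\leq g_4$. Then $\phi$ is invariant under positive mutation. If $\phi$ is invariant under reversal, it is invariant under all Conway mutations.
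\end{corollary}

\begin{proof}
Theorem~\ref{thm:genusone} gives $2\,|\phi(K)-\phi(K')|\leq1$.
\end{proof}

This applies to $\tau$ and to half of Rasmussen's invariant over any field. For the finer results, we need the following observation of Ruberman \cite{Rub87}; see also \cite{DGST}.

\begin{lemma}\label{lem:conway}
A Conway mutation of an unoriented knot is a composite of at most two genus 2 mutations along surfaces in its complement.
\end{lemma}

\begin{proof}
Let $\iota_i$ be the half-rotation which swaps the two ends of each arc of $T_i$. Tubing $F$ along $T_i$ gives a surface of genus 2. The involution $\iota_i$ extends over the two solid tubes, flipping each arc. On the tubed surface, this extension has six fixed points, so it is hyperelliptic. Mutation along the tubed surface thus has the same effect as reglueing along $F$ by $\iota_i$. Since $K$ is connected, $\iota_1\neq\iota_2$, and the third half-rotation is $\iota_1\iota_2$.
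\end{proof}

\section{An inequality for 4-manifolds with an involution}\label{sec:inequality}

The aim of this section is the following result. Here, $X$ need not be the manifold from section~\ref{sec:cobordism}.

\begin{proposition}\label{prop:inequality}
Let $(X,\s)$ be a compact connected $\Spinc$ 4-manifold with $b_1(X)=0$, $\sigma(X)=0$ and $b^+(X)\leq2$. Let $g$ be an orientation-preserving involution of $X$ which acts trivially on $H^2(X;\R)$ and has a quaternionic lift to $\s$. Suppose $\partial X=M\sqcup gM$, where $M$ is a disjoint union of rational homology spheres $M_1,\dots,M_r$. Then
\[ \sum_{i=1}^r d(M_i,\s|_{M_i})\geq0. \]
\end{proposition}

\subsection*{Finite-dimensional approximation}
We first state the results that we use. For a representation $R$, let $R^+$ be its one-point compactification and $\Th(R)$ its mod 2 Thom class in reduced Borel cohomology. Write $H^*(BS^1)=\F[u]$.

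Let $N$ be a disjoint union of rational homology spheres with a metric, a $\Spinc$-structure and a reference connection with flat determinant. For $\lambda\gg0$, let $V(N)$ be the subspace of the Coulomb slice $i\ker d^*\oplus\Gamma(S)$ spanned by the eigenvectors of $(*d,D)$ with eigenvalues in $(-\lambda,\lambda]$. The eigenvalues in $(-\lambda,0]$ give a subspace $W(N)\oplus E(N)$, where $W(N)$ consists of forms and $E(N)$ of spinors. Manolescu \cite{Man03} defines an approximate Seiberg--Witten flow on $V(N)$, with an $S^1$-equivariant Conley index $I(N)$ such that $I(N)^{S^1}\simeq W(N)^+$. This flow is the product of the flows of the components of $N$. He also defines a rational number $n(N)$ in terms of $\eta$-invariants. It is additive under disjoint union and invariant under isometries and conjugation.

\begin{enumerate}[(A)]
\item Suppose $N$ is connected. Let $k(N)$ be the least integer $k$ for which $u^k\Th(W(N))$ is the restriction of a class in $\widetilde H^*_{S^1}(I(N))$. Then
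\[ d(N,\s)=2\bigl(k(N)-\dim_\C E(N)-n(N)\bigr). \]
The expression in brackets is the Fr\o yshov invariant $\delta$ of \cite{Man16}. The formula follows from the identifications of the Borel homology of Manolescu's spectrum with monopole Floer homology \cite{LM}, and of the latter with $HF^+$ \cite{Taubes,CGH}. These preserve absolute gradings \cite{LM,CG,Ramos}.

\item Let $X$ be a compact connected $\Spinc$ 4-manifold with $\partial X=N$, $b_1(X)=0$ and a metric which is cylindrical near $N$. The Atiyah--Patodi--Singer index of its Dirac operator is
\[ \ind_\C D_X=\tfrac18\bigl(c_1^2-\sigma(X)\bigr)+n(N). \]

\item For such $X$, finite-dimensional approximation of the Seiberg--Witten map yields the relative Bauer--Furuta map, an $S^1$-equivariant map
\[ f\colon \U^+\longrightarrow\V^+\wedge I(N). \]
Here, $\U=\U_\R\oplus\U_\C$ and $\V=\V_\R\oplus\V_\C$ are finite-dimensional spaces of forms and spinors on $X$, and
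\[ \dim_\C\U_\C-\dim_\C\V_\C=\ind_\C D_X+\dim_\C E(N). \]
Suppose the reference connection on $X$ has flat determinant. Then on $S^1$-fixed sets, $f$ is homotopic to the compactification of a linear injection $\U_\R\to\V_\R\oplus W(N)$, given by $d^+$ and the spectral boundary projection. Its cokernel is naturally identified with $iH^+(X)$.
\end{enumerate}
For (B) and (C), see \cite[sections 6 and 9]{Man03} and \cite{Kh}. We use the construction of \cite{Kh}, which allows $N$ to be disconnected.

\subsection*{The extra symmetry}
Let $G=\Pin(2)=S^1\cup jS^1$, where $j^2=-1$ and $jz=\bar zj$. Let $\widetilde\R$ be the sign representation of $G/S^1$ and $\HH$ the standard representation of $G$. Then
\[ H^*(BG)=\F[q,v]/(q^3), \]
where $q$ and $v$ are the Euler classes of $\widetilde\R$ and $\HH$, respectively \cite[section 2]{Man16}.

For a pointed $S^1$-space $B$, let $\N B$ be the space $B\wedge B$ with the $G$-action
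\[ z\cdot(x,y)=(z\cdot x,\ \bar z\cdot y),\qquad j\cdot(x,y)=((-1)\cdot y,\ x). \]
Note that $(\N B)^{S^1}=\N(B^{S^1})$. For a representation $R$ of $S^1$, we have $\N(R^+)=(\Ind R)^+$, where $\Ind$ denotes induction to $G$. For example, $\Ind\C=\HH$.

\begin{lemma}\label{lem:equivariant}
Under the hypotheses of proposition~\ref{prop:inequality}, the class $c_1(\s)$ is torsion, and the map $f$ in \textup{(C)} can be chosen $G$-equivariant, such that:
\begin{enumerate}[(i)]
\item $\U_\C$ and $\V_\C$ are sums of copies of $\HH$;
\item on $S^1$-fixed sets, $f$ is $G$-homotopic to the compactification of a linear injection with cokernel $\widetilde\R^{\,b^+(X)}$;
\item $I(\partial X)$ is $G$-homotopy equivalent to $\N I(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a $g$-invariant metric which is cylindrical near the boundary, and let $\J$ be the quaternionic lift. Its existence gives $g^*c_1(\s)=-c_1(\s)$, so $c_1(\s)$ is torsion. Take a connection with flat determinant which is in product form near $\partial X$. By averaging it with its image under $\J$, we obtain a $\J$-invariant connection with the same properties. We use it as the reference connection.

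Let $j$ act on spinors by $\psi\mapsto\J\circ\psi\circ g$ and on imaginary-valued forms by $-g^*$. Together with the constant gauge transformations, this defines an action of $G$. The element $j$ is the composite of an isometry and charge conjugation. So the Seiberg--Witten map on $X$, the restriction to $\partial X$ and the flow on $\partial X$ are $G$-equivariant.

The construction of $f$ in \cite{Kh} needs no perturbation in our case. We check that its remaining ingredients can be chosen $G$-invariant; the analytic estimates are unaffected by this.
\begin{itemize}
\item The gauge slice consists of coclosed 1-forms $a$ whose restriction to $\partial X$ is coclosed and for which $*a$ has integral zero over each boundary component. These conditions are preserved by $-g^*$.
\item The Sobolev norms, the balls they define and the spectral subspaces on $\partial X$ are invariant, because the metric and the reference connection are.
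\item The space $\V$ may be any sufficiently large member of an exhausting sequence of finite-dimensional subspaces, and we choose these to be invariant. Then $\U$ is invariant, being the preimage of $\V\oplus V(\partial X)$ under an equivariant linear map.
\item The index pair representing $I(\partial X)$ is chosen to contain a certain pair of compact sets, obtained by restricting approximate solutions on $X$ to the boundary. These sets are invariant. The theorem providing such an index pair \cite[theorem 4]{Man03} holds equivariantly for every compact Lie group.
\end{itemize}
So $f$ is $G$-equivariant.

Part (i) holds because $j$ is antilinear and squares to $-1$ on spinors. On $S^1$-fixed sets, both the Seiberg--Witten map and the flow are linear. The homotopy in (C) is given by following this linear flow and contracting the positive eigenspaces, so it is equivariant. The element $j$ acts on $iH^+(X)$ by $-g^*=-1$. This proves (ii).

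Finally, $(x,y)\mapsto x+jy$ identifies $V(M)\times V(M)$ with $V(\partial X)=V(M)\oplus V(gM)$. Under this identification, the flow is the product of two copies of the flow of $M$, and the $G$-action is the one in the definition of $\N$. The product of two copies of an $S^1$-invariant index pair for $M$ is therefore a $G$-invariant index pair for $\partial X$, with quotient $\N I(M)$. Part (iii) follows from the uniqueness of the equivariant Conley index.
\end{proof}

The next lemma is an instance of Evens' multiplicative transfer \cite{Evens}.

\begin{lemma}\label{lem:norm}
Let $B$ be a pointed $S^1$-CW complex with $B^{S^1}\simeq W^+$ for a real vector space $W$. If $u^k\Th(W)$ extends to a class in $\widetilde H^*_{S^1}(B)$, then $v^k\Th(\Ind W)$ extends to a class in $\widetilde H^*_G(\N B)$.
\end{lemma}

\begin{proof}
The action of $G$ on $B\wedge B$ factors through the wreath product $S^1\wr\Z/2$. The reduced Borel construction for this group is
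\[ (E\Z/2)_+\wedge_{\Z/2}(B_{hS^1}\wedge B_{hS^1}), \]
where $B_{hS^1}$ is the reduced Borel construction of $B$. For $x\in\widetilde H^m_{S^1}(B)$, this space carries Steenrod's external square of $x$. Pulling back, we obtain a class $\N x\in\widetilde H^{2m}_G(\N B)$. It is natural with respect to $S^1$-maps, and its underlying non-equivariant class is $x\wedge x$. Mod 2 Thom classes are characterised by their underlying classes, so $\N\Th(R)=\Th(\Ind R)$ for every representation $R$.

Now $u^k\Th(W)$ is the restriction of $\Th(W\oplus\C^k)$ to $W^+$. By naturality, $\N(u^k\Th(W))$ is the restriction of $\Th(\Ind W\oplus\HH^k)$ to $(\Ind W)^+$, which is $v^k\Th(\Ind W)$. So if $x$ extends $u^k\Th(W)$, then $\N x$ is the desired class.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:inequality}]
Let $k=\sum_i k(M_i)$. The product of the classes provided by (A) is an extension of $u^k\Th(W(M))$ over $I(M)=\bigwedge_i I(M_i)$. By lemmas~\ref{lem:equivariant}(iii) and~\ref{lem:norm}, there is a class $y\in\widetilde H^*_G(I(\partial X))$ whose restriction to the $S^1$-fixed set is $v^k\Th(W(\partial X))$.

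Write $\U_\C\cong\HH^a$ and $\V_\C\cong\HH^b$. By the Thom isomorphism,
\[ f^*(\Th(\V)\wedge y)=c\cdot\Th(\U) \]
for some $c\in H^*(BG)$. We restrict both sides to $\U_\R^+$. The right-hand side becomes $c\,v^a\Th(\U_\R)$. By lemma~\ref{lem:equivariant}(ii), the left-hand side becomes $q^{b^+(X)}v^{b+k}\Th(\U_\R)$. Hence
\[ q^{b^+(X)}\,v^{b+k}=c\,v^a\quad\text{in }\F[q,v]/(q^3). \]
Since $b^+(X)\leq2$, this forces $k\geq a-b$.

On the other hand, $c_1^2=\sigma(X)=0$, so (B) and (C) give
\[ 2(a-b)=n(\partial X)+\dim_\C E(\partial X)=2n(M)+2\dim_\C E(M). \]
Thus $k-\dim_\C E(M)-n(M)\geq0$. By (A), this is the claimed inequality.
\end{proof}

\section{Mutation invariance of correction terms}\label{sec:d}

\begin{theorem}\label{thm:d}
Let $Y'$ be obtained from a rational homology sphere $Y$ by a mutation of genus $h\leq2$. Then the bijection from lemma~\ref{lem:spinc} satisfies $d(Y,\s)=d(Y',\s')$ for all $\s\in\Spinc(Y)$.
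\end{theorem}

\begin{proof}
By lemmas~\ref{lem:homology} and~\ref{lem:spinc}, the manifold $X$ from definition~\ref{def:X} satisfies the hypotheses of proposition~\ref{prop:inequality}, with $M=Y\sqcup-Y'$. The correction term changes sign under orientation reversal, so $d(Y,\s)-d(Y',\s')\geq0$. Since $b^-(X)=h$, the proposition also applies to $-X$, which gives the opposite inequality.
\end{proof}

The restriction on the genus is necessary.

\begin{proposition}\label{prop:sharp}
For every $h\geq3$, there are $\Z$-homology spheres which are related by a genus $h$ mutation and have different correction terms.
\end{proposition}

\begin{proof}
Let $F$ be a Heegaard surface of genus $h$ in $S^3$. For a mapping class $\varphi$ of $F$, let $Y_\varphi$ be the result of reglueing by $\varphi$. If $\varphi$ is a product of hyperelliptic involutions, it acts on $H_1(F)$ by $\pm1$, so $Y_\varphi$ is a $\Z$-homology sphere. Moreover, $Y_\varphi$ is then connected to $S^3$ by a sequence of genus $h$ mutations through $\Z$-homology spheres.

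By Johnson's theorem \cite{J79}, the Torelli group of $F$ is generated by the maps $t_at_b^{-1}$, where $a$ and $b$ are disjoint non-separating curves which cobound a subsurface of genus one. In the standard picture of such a pair, there is a hyperelliptic involution $\iota$ with $\iota(a)=b$. Then
\[ t_at_b^{-1}=(t_a\iota t_a^{-1})\,\iota \]
is a product of two hyperelliptic involutions. So the previous paragraph applies to every $\varphi$ in the Torelli group.

The trefoil is a separating curve on the genus 2 Heegaard surface formed by two of its fibres, and hence on $F$ after stabilisation. The Dehn twist about it lies in the Torelli group. This twist or its inverse produces the Poincar\'e sphere, which has $d=\pm2$. So one of the mutations in the sequence changes $d$.
\end{proof}

\begin{remark}
Suppose $K,K'\subset S^3$ are related by a positive mutation. In the $n$-fold cyclic branched cover, the Conway sphere lifts to the curve $y^n=(x^2-1)/(x^2-4)$ of genus $n-1$. The half-rotation lifts to the hyperelliptic involution $(x,y)\mapsto(-x,y)$. So by theorem~\ref{thm:d}, the 3-fold branched covers of $K$ and $K'$ have the same correction terms. The theorem says nothing about $n\geq4$. This is consistent with \cite{GP}, where correction terms of covers of 2-power degree are used to show that the Conway knot has infinite concordance order.
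\end{remark}

\section{Knot Floer complexes of mutants}\label{sec:knots}

Let $J$ be a knot in a $\Z$-homology sphere $Y$. The complex $\CFK(J)$ is finitely generated and free over $\F[U,V]$. It has a bigrading $(\mathrm{gr}_U,\mathrm{gr}_V)$, in which $U$ and $V$ have degrees $(-2,0)$ and $(0,-2)$. After inverting $UV$, its homology is free of rank one over $\F[U^{\pm1},V^{\pm1}]$. We use the following properties from \cite[sections 3, 4 and 7]{OSK}; see \cite{DHST} for the translation to $\F[U,V]$.
\begin{enumerate}[(a)]
\item $\CFK(J)$ does not depend on the orientation of $J$. Connected sum corresponds to the tensor product, and mirroring to the dual complex.
\item Let $A_0(J)$ be the subcomplex on which $\mathrm{gr}_U=\mathrm{gr}_V$. It is a complex over $\F[UV]$. For large odd $N$, it computes $HF^-$ of the $N$-surgery $Y_N(J)$ in its unique self-conjugate $\Spinc$-structure, up to a grading shift which only depends on $N$.
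\end{enumerate}
Let $d_0(J)$ be the maximal grading of a non-torsion class in $H_*(A_0(J))$. We will also use that mutation preserves Seifert framings. Indeed, the definition of $\eta$ applies equally to the complement of a link disjoint from $F$. It gives an isomorphism on $H_1$ which is $-1$ on the peripheral classes in $Y_1$ and $+1$ on those in $Y_2$.

\begin{theorem}\label{thm:knots}
Let $K$ be a knot in a $\Z$-homology sphere $Y$, and let $K'\subset Y'$ be a genus 2 mutant or a Conway mutant of $K$. Then $\CFK(K)\simeq C_0\oplus A$ and $\CFK(K')\simeq C_0\oplus A'$ as bigraded complexes, where $A$ and $A'$ are acyclic.
\end{theorem}

\begin{proof}
Write $C=\CFK(K)$ and $C'=\CFK(K')$. Call a chain map \textbf{local} if it preserves the bigrading and induces an isomorphism on homology after inverting $UV$. We first construct local maps in both directions. By lemma~\ref{lem:conway} and (a), it suffices to do so for a single genus 2 mutation.

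Form the connected sum with $(-Y,-K)$ in a ball disjoint from the mutation surface. Then
\[ J'=K'\#-K\subset Y'\#-Y\quad\text{is a genus 2 mutant of}\quad J=K\#-K\subset Y\#-Y, \]
and so are the $N$-surgeries on these knots. For odd $N$, the bijection from lemma~\ref{lem:spinc} matches their self-conjugate $\Spinc$-structures. So theorem~\ref{thm:d} and (b) give
\[ d_0(J')=d_0(J). \]
By (a), $\CFK(J)\simeq\Hom(C,C)$ and $\CFK(J')\simeq\Hom(C,C')$. The identity of $C$ is a non-torsion cycle of bidegree $(0,0)$, so $d_0(J)$ is even and non-negative. Hence $\Hom(C,C')$ contains a non-torsion cycle of bidegree $(2m,2m)$ for some $m\geq0$. Multiplying it by $(UV)^m$, we obtain a non-torsion cycle $\alpha$ of bidegree $(0,0)$.

Every non-zero homogeneous element of $\F[U^{\pm1},V^{\pm1}]$ is a unit. So after inverting $UV$, the complexes $C$ and $C'$ are homotopy equivalent to their homologies, which have rank one, and $\alpha$ induces an isomorphism between these. Thus $\alpha\colon C\to C'$ is local. Exchanging the roles of $K$ and $K'$, we obtain a local map $\beta\colon C'\to C$.

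The complexes $C$ and $C'$ have only finitely many endomorphisms of bidegree $(0,0)$. So there is an $l\geq1$ such that $e=(\beta\alpha)^l$ and $e'=(\alpha\beta)^l$ are both idempotent. The map $\alpha$ restricts to an isomorphism $eC\to e'C'$, with inverse $(\beta\alpha)^{l-1}\beta$. Set $C_0=eC$, $A=(1-e)C$ and $A'=(1-e')C'$. The idempotents $e$ and $e'$ are local, so they induce the identity on the localised homology. Hence $A$ and $A'$ are acyclic.
\end{proof}

In the terminology of \cite{Hom}, mutant knots in $S^3$ are thus stably equivalent, and corollary~\ref{cor:intro} follows.

We conclude with the multivariable version. Let $L\subset S^3$ be an oriented link with components $L_1,\dots,L_n$. Its $H$-function $H_L$ is defined on the lattice
\[ \mathcal H(L)=\prod_{i=1}^n\Bigl(\Z+\tfrac12\operatorname{lk}(L_i,L\smallsetminus L_i)\Bigr). \]
The value $-2H_L(w)$ is the maximal grading of a non-torsion class in the subcomplex of the link Floer complex at Alexander filtration level $w$.

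For a non-singular framing matrix $\Lambda$, the $\Spinc$-structures on the surgery $S^3_\Lambda(L)$ are identified with $\mathcal H(L)/\Lambda\Z^n$. Conjugation acts by $w\mapsto-w$, and the oriented meridians act by the unit translations. For fixed $w$ and sufficiently large diagonal entries of $\Lambda$, the large surgery formula \cite[section 4]{BG} states that
\begin{equation}\label{eq:large}
d(S^3_\Lambda(L),[w])=\theta(\Lambda,w)-2H_L(w),\tag{$\dagger$}
\end{equation}
where $\theta$ depends only on $\Lambda$ and $w$.

\begin{theorem}\label{thm:links}
Let $L'$ be a genus 2 mutant of an oriented link $L\subset S^3$. Orient $L'$ by reversing the components in $Y_1$ and keeping the orientations of those in $Y_2$. Then $L$ and $L'$ have the same linking numbers, and $H_L=H_{L'}$.
\end{theorem}

\begin{proof}
With these orientations, the isomorphism $\eta$ for the link complements takes oriented meridians and longitudes to oriented meridians and longitudes. So the linking numbers agree, and $S^3_\Lambda(L')$ is a genus 2 mutant of $S^3_\Lambda(L)$.

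Fix $w$ and choose the diagonal entries of $\Lambda$ large and such that $\det\Lambda$ is odd. This is possible by induction on $n$, choosing the parity of one diagonal entry at a time. By lemma~\ref{lem:spinc}(i), the bijection $\s\mapsto\s'$ is a translation of $\mathcal H(L)/\Lambda\Z^n$ which commutes with $w\mapsto-w$. So it is translation by an element of order at most 2 in the group $\Z^n/\Lambda\Z^n$. This group has odd order, so the bijection is the identity. Now theorem~\ref{thm:d} and \eqref{eq:large} give $H_L(w)=H_{L'}(w)$.
\end{proof}

By the tubing construction in lemma~\ref{lem:conway}, this applies in particular to any Conway mutation of a link which maps each open strand of the mutating tangle to itself. The orientation rule then reverses the closed components of that tangle, as in \cite{Z1}.

\end{document}
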